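# Sharp percolation transition for the contact process and other monotone factors of i.i.d.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that site percolation in the upper invariant measure of the contact process on $\mathbb Z^d$ has a sharp phase transition for every $d\ge2$:

- below the percolation threshold, the size of the infected cluster of the origin has an exponential tail;
- above it, the infected sites already percolate in a sufficiently thick two-dimensional slab.

Both statements come from a theorem on symmetric monotone functions of a Poisson process that can be approximated, at a superpolynomial rate, by functions of finite range. No Markov property or finite energy is assumed. The proof builds on an idea that Duminil-Copin, Raoufi and Tassion introduced for Poisson–Boolean percolation [DRT2]: in a hypothetical intermediate phase, large-scale influences can be converted into local ones at a polynomial cost.

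## 1 Introduction

**Definition of the model.** Fix $d\ge2$. In the contact process on $\mathbb Z^d$, an infected site recovers at rate $1$, and a healthy site becomes infected at rate $\lambda$ times its number of infected neighbours. Started with all sites infected, the process converges in law to the *upper invariant measure* $\nu_\lambda$. This measure is non-trivial exactly when $\lambda$ exceeds the survival threshold $\lambda_c$; see [Lig].

Distances are measured in the sup norm $\|\cdot\|$. Let $\mathsf B_r^x$ and $\partial\mathsf B_r^x$ be the sets of sites at distance at most $r$ and exactly $r$ from $x$. We omit $x$ when $x=0$. Sites in state $1$ (infected) are called *open*, and $S\leftrightarrow T$ means that a nearest-neighbour path of open sites joins $S$ to $T$. Set
$$\lambda_p:=\inf\{\lambda:\nu_\lambda[0\leftrightarrow\infty]>0\}.$$
Liggett and Steif [LS] proved that $\lambda_p<\infty$.

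**Main result.** Call a function of $r$ *negligible* if it decays faster than every power of $r$. Call a percolation model *strongly supercritical* if, for some $M$, the probability that no infinite open path in $\mathbb Z^2\times[-M,M]^{d-2}$ starts in $\mathsf B_r$ is negligible.

**Theorem 1 (Sharpness for the contact process).** *Let $d\ge2$.*

1. *If $\lambda<\lambda_p$, there is $c>0$ such that, under $\nu_\lambda$, the open cluster of $0$ has at least $n$ sites with probability at most $e^{-cn}$, for all $n\ge1$.*
2. *If $\lambda>\lambda_p$, then $\nu_\lambda$ is strongly supercritical.*

For $d=2$, the first item is a theorem of van den Berg [vdB], whose proof is planar. An extension of that item to all dimensions, by means of the OSSS inequality, was announced in the preprint [Bee]. To our knowledge that preprint was withdrawn, and we do not use it. The second item is the analogue of the Grimmett–Marstrand theorem [GM], and we know of no earlier proof for $d\ge3$. The position of $\lambda_p$ has been studied for spread-out processes [RV] and on trees [FJ]. We do not decide whether $\lambda_p>\lambda_c$ on $\mathbb Z^d$, and we say nothing about $\lambda=\lambda_p$.

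The obstacle to the decision-tree method of [DRT1] is that no finite part of the past certifies that a site is infected. To study connections at scale $n$, one truncates the past at a range that grows with $n$. The OSSS inequality then loses a power of this range, and without a prior rate of decay for the one-arm probability nothing compensates for the loss.

**Monotone factors.** Let $(\mathbb X,\mu)$ be a $\sigma$-finite measure space, split into two parts $\mathbb X^+$ and $\mathbb X^-$. For $s\in\mathbb R$, let $\mu_s$ equal $e^{s}\mu$ on $\mathbb X^+$ and $e^{-s}\mu$ on $\mathbb X^-$. Under $\mathbb P_s$, let $\omega=(\omega_z)_{z\in\mathbb Z^d}$ be independent Poisson processes of intensity $\mu_s$. We call $\omega_z$ the *column* at $z$. Write $\omega\le\omega'$ if $\omega'$ is obtained from $\omega$ by adding points in $\mathbb X^+$ and removing points in $\mathbb X^-$.

A *monotone factor* is a field $X_x=F(\omega_{x+\cdot})\in\{0,1\}$ with $F$ measurable and increasing. We say that $X$

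- is *symmetric* if its law under each $\mathbb P_s$ is invariant under the automorphisms of $\mathbb Z^d$;
- has *range $t$* if $F$ depends only on the columns in $\mathsf B_t$, restricted to a subset of $\mathbb X$ of finite measure;
- is *localisable on $I\subset\mathbb R$* if there are monotone factors $X^t$ of range $t$, for $t\ge1$, such that
$$\mathsf e(t):=\sup_{s\in I}\mathbb P_s[X_0\ne X_0^t]\quad\text{is negligible.}$$

Define three thresholds:
$$\widetilde s_c:=\inf\{s:\inf_{r\ge1}\mathbb P_s[\mathsf B_r\leftrightarrow\partial\mathsf B_{2r}]>0\},\qquad s_c:=\inf\{s:\mathbb P_s[0\leftrightarrow\infty]>0\},$$
$$\overline s_c:=\inf\{s:X\text{ is strongly supercritical under }\mathbb P_s\}.$$
They satisfy $\widetilde s_c\le s_c\le\overline s_c$.

**Theorem 2 (Sharpness for monotone factors).** *Let $d\geq2$ and let $X$ be a symmetric monotone factor. There is no interval of positive length inside $(\widetilde s_c,\overline s_c)$ on which $X$ is localisable. In particular, if $X$ is localisable on every compact interval, then $\widetilde s_c=s_c=\overline s_c$.*

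**Attractive spin systems.** Let $c_+,c_-\ge0$ be functions on $\{0,1\}^{\mathbb Z^d}$ that depend on finitely many coordinates other than $0$ and are invariant under the lattice symmetries fixing $0$. Assume that $c_+$ is increasing and $c_-$ is decreasing. In a configuration $\chi$, let the site $x$ flip from $0$ to $1$ at rate $\lambda c_+(\chi_{x+\cdot})$, and from $1$ to $0$ at rate $c_-(\chi_{x+\cdot})$. Define $\nu_\lambda$ and $\lambda_p$ as before. Let $\lambda_p^*$ be the supremum of the $\lambda$ for which the closed sites percolate.

**Theorem 3.** *Assume that, for all but countably many $\lambda$, the density of the process started from all ones converges exponentially fast. Then both items of Theorem 1 hold. Moreover, the closed sites are strongly supercritical for $\lambda<\lambda_p^*$, and their one-arm probability is negligible for $\lambda>\lambda_p^*$.*

The contact process satisfies the assumption for every $\lambda\neq\lambda_c$. Indeed, by self-duality, the excess density at time $T$ equals $\mathbb P[T<\tau<\infty]$, where $\tau$ is the extinction time of the process started from one site. This probability decays exponentially for $\lambda>\lambda_c$ [Lig, Theorem I.2.30] and for $\lambda<\lambda_c$ [BG]. Theorem 3 thus contains Theorem 1, and also covers the healthy sites.

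**Strategy of the proof of Theorem 2.** We argue by contradiction, under the following hypothesis:

> **(H)** $X$ is a symmetric monotone factor, localisable on $[a,2b-a]\subset(\widetilde s_c,\overline s_c)$, where $a<b$.

Under (H), connections have at least polynomial probability because $a>\widetilde s_c$. The first lemma says the same of disconnections.

**Lemma 4.** *Assume (H). There is an integer $k\ge2$ such that $\mathbb P_b[\mathsf B_r\nleftrightarrow\partial\mathsf B_{r^k}]\ge r^{-dk}$ for all large $r$.*

With both bounds available, errors of approximation can be absorbed by a small change of $s$.

**Lemma 5.** *Assume (H) and set $\sigma:=(b-a)/3$. There are a finite-range monotone factor $Y$ and a negligible function $\mathsf r$ such that, for $s\in[a+\sigma,b-\sigma]$, $0\le\ell\le n/2$ and $E=\{\mathsf B_\ell\leftrightarrow\partial\mathsf B_n\}$,*
$$\mathbb P_{s-\sigma}[X\in E]-\mathsf r(n)\le\mathbb P_s[Y\in E]\le\mathbb P_{s+\sigma}[X\in E]+\mathsf r(n).$$

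Finally, finite-range factors have no intermediate phase.

**Lemma 6.** *Let $Y$ be a finite-range monotone factor and $s<s'$. If $\mathbb P_s[0\leftrightarrow\partial\mathsf B_n]$ is not negligible, then $\mathbb P_{s'}[\mathsf B_r\nleftrightarrow\infty]$ decays exponentially in $r$.*

*Proof of Theorem 2.* If the theorem fails, then (H) holds for some $a<b$. Since $a>\widetilde s_c$, a union bound over $\partial\mathsf B_n$ gives
$$\mathbb P_a[0\leftrightarrow\partial\mathsf B_n\text{ in }X]\ge cn^{1-d}.\tag{1}$$
By Lemma 5, the one-arm probability of $Y$ at $a+\sigma$ is not negligible. Apply Lemma 6 with $s'=b-\sigma$, then Lemma 5 with $\ell=r$ and $n=r^k$. We find that $\mathbb P_b[\mathsf B_r\nleftrightarrow\partial\mathsf B_{r^k}\text{ in }X]$ is negligible, which contradicts Lemma 4. ∎

Three ingredients come from [DRT2]: a differential inequality derived only above $\widetilde s_c$, the use of a polynomial connection bound to control large-scale influences, and the OSSS inequality. The conversion of influences in [DRT2] relies on the independence of the balls outside an explored cluster. We replace it by Lemma 8, which needs only positive association.

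Interpolating towards a finite-range model, in a regime defined by a disconnection bound, is the scheme of Duminil-Copin, Goswami, Rodriguez and Severo [DGRS]; see also [Sev], and [Mui] for another approach to Gaussian fields. As in [DGRS], the disconnection bound uses the sprinkling argument of Benjamini and Tassion [BT]. Section 4.2 adapts to dependent fields the argument that Diskin, Easo, Radhakrishnan, Sudakov and Tassion gave for Bernoulli percolation [DERST].

**Organization of the article.** Section 2 collects tools. Sections 3 and 4 prove Lemmata 5 and 6. Section 5 proves Lemma 4, without using Lemma 5, and then Theorem 3.

## 2 Background

**Further notation.** A function of $\omega$ is *local* if it depends on finitely many columns, restricted to a set of finite measure. For a $\{0,1\}$-valued $f$, the *influence* $\mathrm{Inf}_z(f)$ is the probability that resampling $\omega_z$ changes $f$. When further independent variables are present, we apply the inequalities below conditionally on them. Constants $c,C$ may change from line to line.

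**FKG inequality.** Bounded increasing functions of $\omega$ are positively correlated [LP, Chapter 20].

**Russo's formula.** Let $f$ be a local increasing indicator. Then $s\mapsto\mathbb E_s[f]$ is smooth. Russo's formula and the Poincaré inequality in each column [LP, Chapters 18 and 19] give
$$\frac{d}{ds}\mathbb E_s[f]=\sum_z\int\mathbb P_s[\text{adding }v\text{ to }\omega_z\text{ changes }f]\,\mu_s(dv)\ge\frac12\sum_z\mathrm{Inf}_z(f).\tag{Russo}$$

**OSSS inequality.** Suppose that an algorithm determines a local indicator $f$ by revealing columns one at a time, and that it reveals $\omega_z$ with probability $\mathrm{Rev}_z$. Then [OSSS]
$$\mathrm{Var}_s(f)\le\sum_z\mathrm{Rev}_z\,\mathrm{Inf}_z(f).\tag{OSSS}$$

**Sprinkling.** For $\varepsilon>0$, couple $\omega\sim\mathbb P_s$ and $\omega'\sim\mathbb P_{s+\varepsilon}$ as follows. Add independent points in $\mathbb X^+$ with intensity $(e^{s+\varepsilon}-e^s)\mu$, and keep each point in $\mathbb X^-$ with probability $e^{-\varepsilon}$. Then $\omega\le\omega'$, and the pairs $(\omega_z,\omega_z')$ are i.i.d.

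**Lemma 7.** *Set $\gamma:=1-e^{-\varepsilon/2}$. Let $A$ be a local increasing event with $\mathbb P_s[A]\ge q>0$, and let $u\in(0,1)$. With probability at least $1-u$,*
$$\mathbb P[\omega'\in A\mid\omega]\ge(qu)^{1/\gamma}.$$

*Proof.* We use reverse hypercontractivity in the following form, which follows from [MOS, Corollary 1.11] and the reverse Hölder inequality. Let $\xi$ be a finite family of independent random variables. Obtain $\widetilde\xi$ by resampling each of them independently with probability $1-e^{-\varepsilon}$. Then, for all events $A$ and $B$,
$$\mathbb P[\xi\in B,\ \widetilde\xi\in A]\ge(\mathbb P[\xi\in A]\,\mathbb P[\xi\in B])^{1/\gamma}.\tag{2}$$

Restrict $\omega$ to a window of finite measure that determines $A$. Write it as a superposition of $n$ i.i.d. Poisson processes and apply (2) to these. As $n\to\infty$, the resulting pair converges in total variation to $(\omega,\widetilde\omega)$. Here $\widetilde\omega$ keeps each point of $\omega$ with probability $e^{-\varepsilon}$ and adds independent points with intensity $(1-e^{-\varepsilon})\mu_s$.

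Since $(1-e^{-\varepsilon})e^s\le e^{s+\varepsilon}-e^s$, we can arrange that $\widetilde\omega\le\omega'$. As $A$ is increasing, (2) therefore holds for $(\omega,\omega')$. Let $B$ be the event on which the claimed bound fails. Then $(q\,\mathbb P_s[B])^{1/\gamma}\le(qu)^{1/\gamma}$, so $\mathbb P_s[B]\le u$. ∎

## 3 Proof of Lemma 5

### 3.1 Two technical statements

The first statement bounds the effect of a modification of large size by a sum of local influences.

**Lemma 8.** *Let $f,g$ be local increasing indicators. Let $A$ be an event of positive probability that depends only on the columns in a finite set $\Lambda$, and suppose that $f=g$ on $A$. Assume either that $A$ is increasing and $g\ge f$, or that $A$ is decreasing and $g\le f$. Then*
$$\mathbb P_s[f\ne g]\le\frac1{\mathbb P_s[A]}\sum_{z\in\Lambda}\mathrm{Inf}_z(f).$$

*Proof.* In the first case, FKG gives $\mathbb E_s[f]\le\mathbb E_s[g]\le\mathbb E_s[g\mid A]=\mathbb E_s[f\mid A]$. In the second case the inequalities are reversed. In both cases,
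$$\mathbb P_s[f\neq g]=|\mathbb E_s[g]-\mathbb E_s[f]|\le\frac{|\mathrm{Cov}(f,\mathbf 1_A)|}{\mathbb P_s[A]}.$$
Let $\widehat\omega$ be $\omega$ with the columns in $\Lambda$ resampled. It is independent of $\mathbf 1_A(\omega)$, so the covariance equals $\mathbb E[\mathbf 1_A(\omega)(f(\omega)-f(\widehat\omega))]$. Its absolute value is at most $\mathbb P[f(\omega)\neq f(\widehat\omega)]$. Resampling one column at a time bounds this by $\sum_{z\in\Lambda}\mathrm{Inf}_z(f)$. ∎

The second statement is a standard consequence of symmetry. It plays the role of the connection bound in [DRT2].

**Lemma 9.** *Let $X$ be a symmetric monotone factor and $a>\widetilde s_c$. For all large $r$ and all $x,y\in\mathsf B_r$,*
$$\mathbb P_a[x\leftrightarrow y\text{ in }\mathsf B_{2r}]\ge2r^{-4d^2}.$$

*Proof.* By (1) and symmetry, some $w\in\partial\mathsf B_n$ with $w_1=n$ is connected to $0$ in $\mathsf B_n$ with probability at least $cn^{2-2d}$. Reflect in the hyperplane $\{x_1=n\}$ and use FKG. With probability at least $cn^{4-4d}$, the sites $0$ and $2ne_1$ are connected within distance $n$ of the segment joining them. Opening one more site, at a constant cost, handles odd distances.

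Now join $x$ to $y$ by at most $d$ axis-parallel segments in $\mathsf B_r$. By FKG, the probability in the statement is at least $cr^{-4d(d-1)}$. ∎

### 3.2 Interpolation between consecutive ranges

Assume (H), take $k$ from Lemma 4, and fix $E=\{\mathsf B_\ell\leftrightarrow\partial\mathsf B_n\}$ with $\ell\le n/2$. Let $t$ be large, and suppose that $R:=(4t)^k<n/4$.

Give the sites independent uniform labels in $[0,1]$. For $u\in[0,1]$, set $H_x:=X_x^{2t}$ if the label of $x$ is at most $u$, and $H_x:=X_x^t$ otherwise. Put
$$f:=\mathbf 1_{H\in E},\qquad\varphi(u,s):=\mathbb E_s[f],\qquad\mathsf e'(t):=\mathsf e(t)+\mathsf e(2t).$$
Whatever the labels, $H_x$ is an increasing function of the columns in $\mathsf B^x_{2t}$, and it differs from $X_x$ with probability at most $\mathsf e'(t)$.

We claim that there is $t_0$, independent of $\ell$ and $n$, such that
$$|\partial_u\varphi|\le t^{-1}\,\partial_s\varphi\qquad\text{for }t\ge t_0,\ s\in[a,b].\tag{3}$$

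Let $f_x^+$ and $f_x^-$ be the values of $f$ after all sites of $\mathsf B_{4t}^x$ are opened, respectively closed. Switching $H_x$ between $X^t_x$ and $X_x^{2t}$ can change $f$ only if $X_x^t\ne X_x^{2t}$ and $f_x^+\neq f_x^-$. The first event depends on the columns in $\mathsf B^x_{2t}$. The second depends on the other columns and on the labels. Hence
$$|\partial_u\varphi|\le\mathsf e'(t)\sum_x\big(\mathbb P_s[f_x^-\ne f]+\mathbb P_s[f_x^+\ne f]\big).\tag{4}$$
We bound both terms conditionally on the labels.

*Closing the box.* Let $A$ be the decreasing event that $\mathsf B^x_{4t}\nleftrightarrow\partial\mathsf B_R^x$ in $H$. By Lemma 4 and monotonicity in $s$,
$$\mathbb P_s[A]\ge R^{-d}-|\mathsf B_R|\,\mathsf e'(t)\ge\tfrac12R^{-d}.$$
The box $\mathsf B_R^x$ cannot meet both $\mathsf B_\ell$ and $\partial\mathsf B_n$. So on $A$, no open path from $\mathsf B_\ell$ to $\partial\mathsf B_n$ visits $\mathsf B^x_{4t}$, and $f^-_x=f$. Lemma 8 gives
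$$\mathbb P_s[f_x^-\ne f]\le2R^d\sum_{z\in\mathsf B^x_{2R}}\mathrm{Inf}_z(f).\tag{5}$$

*Opening the box.* For $y,y'\in\mathsf B^x_{4t}$, let $g_{y,y'}$ be the indicator that either $H\in E$, or there are paths from $\mathsf B_\ell$ to $y$ and from $y'$ to $\partial\mathsf B_n$ that are open except possibly at $y$ and $y'$.

If $f_x^+\neq f$, consider the first and last visits to $\mathsf B^x_{4t}$ of a path realizing $f_x^+=1$. They show that $g_{y,y'}\ne f$ for some pair. Moreover, $g_{y,y'}=f$ on the increasing event that $y\leftrightarrow y'$ in $H\cap\mathsf B^x_{8t}$. By Lemma 9, this event has probability at least
$$2(4t)^{-4d^2}-|\mathsf B_{8t}|\,\mathsf e'(t)\ge(4t)^{-4d^2}.$$
Lemma 8 and a union bound over the pairs give
$$\mathbb P_s[f_x^+\ne f]\le|\mathsf B_{4t}|^2(4t)^{4d^2}\sum_{z\in\mathsf B^x_{10t}}\mathrm{Inf}_z(f).\tag{6}$$

Insert (5) and (6) into (4) and use (Russo). This yields $|\partial_u\varphi|\le t^C\mathsf e'(t)\,\partial_s\varphi$, with $C$ depending only on $d$ and $k$. Since $\mathsf e'$ is negligible, (3) follows.

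Integrating (3) along straight lines in the $(u,s)$-plane gives, whenever $s$ and $s+1/t$ lie in $[a,b]$,
$$\mathbb P_s[X^t\in E]\le\mathbb P_{s+1/t}[X^{2t}\in E],\qquad\mathbb P_s[X^{2t}\in E]\le\mathbb P_{s+1/t}[X^t\in E].$$

Increase $t_0$ so that $2/t_0\le\sigma$, and set $Y:=X^{t_0}$. Apply these inequalities for $t=t_0,2t_0,4t_0,\dots$, stopping at the first value $T$ with $(4T)^k\ge n/4$. The total change of $s$ is at most $\sigma$. Replacing $X^T$ by $X$ costs at most $\mathsf r(n):=|\mathsf B_n|\,\mathsf e(T)$, which is negligible because $T\ge cn^{1/k}$. This proves Lemma 5. ∎

## 4 Proof of Lemma 6

Let $Y$ have range $t$, and choose $s<s_1<s_2<s'$. We may assume that $Y_0$ is not almost surely constant. By absolute continuity and continuity in the parameter, both values of $Y_0$ then have probability at least some $c>0$ throughout $[s-1,s']$.

### 4.1 Existence of an infinite cluster

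Let $\theta_n$ be the probability of $\{0\leftrightarrow\partial\mathsf B_n\}$, and set $\Sigma_n:=\sum_{j<n}\theta_j$. For $1\le i\le n$, determine this event by exploring the clusters of $\partial\mathsf B_i$ inside $\mathsf B_n$. Each time $Y_x$ is needed, reveal the columns in $\mathsf B_t^x$.

The column at $z$ is revealed only if some $y\in\mathsf B_{t+1}^z\cap\mathsf B_n$ lies on $\partial\mathsf B_i$ or is connected to it. The latter has probability at most $\theta_{|i-\|y\||}$. The revealments of $z$, summed over $i$, are thus at most $C\Sigma_n$. Summing (OSSS) over $i$, and using (Russo) and $1-\theta_n\ge c$, we get
$$\theta_n'\ge c\,\frac n{\Sigma_n}\,\theta_n\qquad\text{on }[s-1,s'].$$

By [DRT1, Lemma 3.1], a bounded convergent sequence of increasing differentiable functions satisfying this inequality has a threshold $s_*$ with the following property. Below $s_*$ the sequence decays exponentially in $n$, and above $s_*$ its limit is positive. Our assumption forces $s_*\le s$. Hence $Y$ percolates under $\mathbb P_{s_1}$.

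### 4.2 Exponential bound on disconnection

Set $\rho_0:=2t+2$ and $\rho_1:=4t+5$.

**Adding independent noise.** For $\eta\in(0,1/6)$ small enough, the following stochastic dominations hold.

- (a) $Y$ under $\mathbb P_{s_2}$, with each site closed independently with probability $\eta$, dominates $Y$ under $\mathbb P_{s_1}$.
- (b) $Y$ under $\mathbb P_{s_2}$, with each box $\mathsf B_{\rho_1}^x$ opened independently with probability $3\eta$, is dominated by $Y$ under $\mathbb P_{s'}$.

To see this, let $f$ be an increasing indicator of finitely many sites of the noisy field, with noise density $v\le1/2$. The derivative of its mean in $v$ has absolute value $(1-v)^{-1}\sum_x\mathbb P[f^x\ne f]$. Here $f^x$ is the value of $f$ after closing $x$ in case (a), or after opening $\mathsf B^x_{\rho_1}$ in case (b).

Conditionally on the noise, apply Lemma 8 with $A=\{Y_x=0\}$ or $A=\{Y\equiv1\text{ on }\mathsf B^x_{\rho_1}\}$. These events have probability bounded below, by FKG. By (Russo), the derivative in $v$ is at most a constant times the derivative in the parameter. Integration gives (a) and (b).

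Now take $\omega\sim\mathbb P_{s_2}$ and four independent fields $\xi^0,\dots,\xi^3$ of i.i.d. Bernoulli variables of parameter $\eta$. Identify configurations with their sets of open sites, and define
$$\check Y:=Y\setminus\xi^0,\qquad Z^0:=\check Y\cup\bigcup_{w\in\xi^1\cup\xi^2}\mathsf B_{\rho_0}^w,\qquad Z:=Z^0\cup\bigcup_{w\in\xi^3}\mathsf B^w_{\rho_1}.$$
By (a), $\check Y$ percolates. By (b), it suffices to bound the probability of the event $D$ that $\mathsf B_r\nleftrightarrow\infty$ in $Z$.

**Touches.** Let $\mathscr C$ be the union of $\mathsf B_r$ and the clusters of $Z$ that meet it. Let $\mathscr K$ be the union of the infinite clusters of $Z^0$. A *touch* is a site of $\mathscr K$ within distance $\rho_1$ of $\mathscr C$. For every $m$,
$$\mathbb P[D\text{ occurs and there are at least }m\text{ touches}]\le(1-\eta)^m.\tag{7}$$
Indeed, condition on $Z^0$ and on $\xi^3$ outside $\mathscr K$. Define $\mathscr C'$ like $\mathscr C$, but ignoring the points of $\xi^3$ in $\mathscr K$. On $D$ we have $\mathscr C=\mathscr C'$, and no site of $\mathscr K$ within distance $\rho_1$ of $\mathscr C'$ belongs to $\xi^3$.

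**Claim.** *There is $c>0$ such that the following holds with $m=\lfloor cr\rfloor$. Given that $\mathscr C$ equals a finite set $C_0$, there are at least $m$ touches with probability at least $(1-\eta/2)^m$.*

Together with (7), the claim gives $\mathbb P[D]\le\big((1-\eta)/(1-\eta/2)\big)^m$, which proves Lemma 6.

*Proof of the claim.* Put $\alpha:=\log(1-\eta)/\log\eta\in(0,1)$. Choose, in this order:

- $\delta>0$ with $\delta^{1/2}+\delta^{\alpha/2}\le\eta/4$;
- $\rho\ge\rho_0$ with $\mathbb P[\mathsf B_\rho\leftrightarrow\infty\text{ in }\check Y]\ge1-\delta$, which is possible by ergodicity;
- an integer $\ell$ with $(1-\eta^{2|\mathsf B_\rho|})^\ell\le\eta/4$.

Set $m:=\lfloor r/(4\rho(\ell+1))\rfloor$. There are at least $m(\ell+1)$ rays in direction $e_1$ that start in $\mathsf B_r$ and are at mutual distance at least $4\rho$. The $\rho$-neighbourhood of a ray is its *tube*. The tubes are disjoint.

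Let $S:=C_0+\mathsf B_{2t+3}$. Let $Z^S\subset Z^0$ consist of $\check Y\setminus S$ and the boxes $\mathsf B^w_{\rho_0}$ with $w\in(\xi^1\cup\xi^2)\setminus S$. It is independent of $\{\mathscr C=C_0\}$. Fix a large box $\Lambda$. It suffices to show that, with probability at least $(1-\eta/2)^m$, at least $m$ sites within distance $\rho_1$ of $C_0$ are connected to $\Lambda^c$ in $Z^S$. We may then let $\Lambda$ increase to $\mathbb Z^d$.

We grow a set $K$, initially $\Lambda^c$, while maintaining two properties:

- every site of $K\cap\Lambda$ is connected to $\Lambda^c$ in $Z^S$;
- we have revealed only columns within distance $t+1$ of $K$, values of $\xi^0,\xi^2$ within distance $1$ of $K$, and values of $\xi^1$ in the tubes of rays already used.

Suppose that fewer than $m$ sites of $K$ are within distance $\rho_1$ of $C_0$. We describe a step that uses $\ell$ new rays and, with conditional probability at least $1-\eta/2$, adds such a site to $K$. At most $m$ steps are needed, so this proves the claim.

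Let $W$ be the finite set of sites outside $S$ at distance at least $2t+2$ from $K$. On $W$, the fields $\check Y$ and $\xi^2$ still have their unconditional law. Let $\partial_S$ be the set of sites of $W$ adjacent to $S$, and $\partial_K$ the set of those at distance exactly $2t+2$ from $K$. Every site of $W$ with a neighbour outside $W$ lies in $\partial_S\cup\partial_K$. For a connected set $U\subset W$, let $\mathsf C(U)$ be the component of $U$ in $U\cup(\check Y\cap W)$.

*Finding a set halfway between $S$ and $K$.* On each ray, consider the site that follows its last visit to $S$. If this site is not in $W$, then the tube contains a site of $K$ within distance $\rho_1$ of $C_0$. This happens for fewer than $m$ rays. So at least $\ell$ unused rays contain a segment in $W$ from $\partial_S$ to $\partial_K$.

For $v$ on such a segment, let $U_v$ be the component of $v$ in $W\cap\mathsf B^v_\rho$. Either $U_v=\mathsf B_\rho^v$, or $U_v$ meets $\partial_S\cup\partial_K$. In both cases, $\mathsf C(U_v)$ misses $\partial_S\cup\partial_K$ with probability at most $\delta$. By FKG, at least one of the two sets is missed with probability at most $\delta^{1/2}$.

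This holds for $\partial_S$ at the start of the segment, and for $\partial_K$ at its end. So there are equal or consecutive sites $v,v'$ such that $U:=U_v\cup U_{v'}$ satisfies
$$\mathbb P[\mathsf C(U)\cap\partial_S=\emptyset]\le\delta^{1/2},\qquad\mathbb P[\mathsf C(U)\cap\partial_K=\emptyset]\le\delta^{1/2}.\tag{8}$$
Reveal $\xi^1$ on the $\ell$ sets so obtained. With probability at least $1-\eta/4$, one of them is contained in $\xi^1$. Call it $U$ and explore $\mathsf C(U)$, which is then open in $Z^S$.

*Gluing to $K$.* If $U$ meets $\partial_K$, the box of radius $\rho_0$ at a common site joins $\mathsf C(U)$ to $K$.

Otherwise, let $F$ be the set of sites of $\partial_K$ adjacent to the component of $U$ in $U\cup((\check Y\cap W)\setminus\partial_K)$. The set $F$ is independent of $\xi^2$ and of $\xi^0\cap\partial_K$. If $F\subset\xi^0$, then $\mathsf C(U)$ misses $\partial_K$. Thus $\mathbb E[\eta^{|F|}]\le\delta^{1/2}$ by (8), and Jensen's inequality gives
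$$\mathbb P[F\cap\xi^2=\emptyset]=\mathbb E\big[(\eta^{|F|})^\alpha\big]\le\delta^{\alpha/2}.$$
Any site of $F\cap\xi^2$ provides an open box that joins $\mathsf C(U)$ to $K$.

Altogether, with probability at least $1-\eta/2$, the set $\mathsf C(U)$ meets $\partial_S$ and is joined to $K$. In that case, replace $K$ by $K\cup\mathsf C(U)$. Both properties are preserved, and $K$ gains a site of $\partial_S$, at distance at most $2t+4\le\rho_1$ from $C_0$. ∎

## 5 Renormalization of crossing probabilities

### 5.1 The renormalization lemma

The following is a standard argument; compare [Gou] and [DRT2, Section 4]. Paths are either all nearest-neighbour paths or all $*$-paths, meaning that their steps have sup norm $1$.

**Lemma 10.** *For each $n\ge2$ there is $c_0>0$ with the following property. Let $V$ be a stationary random subset of $\mathbb Z^n$, and let $p(L)$ be the probability that $V$ contains a path from $\mathsf B_L$ to $\partial\mathsf B_{2L}$. Suppose that, for $L\ge L_0$, events determined by $V$ in two boxes of radius $2L$ at distance at least $3L$ have covariance at most $\epsilon(L)\le c_0$, with $\epsilon$ negligible. If $p(L_0)\le c_0$, then the probability that $V$ contains a path from $0$ to $\partial\mathsf B_L$ is negligible.*

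*Proof.* A path from $\mathsf B_{10L}$ to $\partial\mathsf B_{20L}$ crosses two annuli of radii $L$ and $2L$, centred at points of $L\mathbb Z^n$ on $\partial\mathsf B_{10L}$ and $\partial\mathsf B_{17L}$. Hence $p(10L)\le C(p(L)^2+\epsilon(L))$, with $C=C(n)\ge1$.

Take $c_0:=1/(4C^2)$. Along the sequence $L=10^iL_0$, induction gives $p(L)\le1/(2C)$. Therefore $p(10L)\le p(L)/2+C\epsilon(L)$, and $p(L)\to0$. For each $j$ we then have $p(10L)\le10^{-j}p(L)+C\epsilon(L)$ for all large $L$ in the sequence. So $p$ is negligible along the sequence. The one-arm probability is monotone in $L$, and the lemma follows. ∎

### 5.2 Proof of Lemma 4

Assume (H). Couple $\omega\sim\mathbb P_b$ and $\omega'\sim\mathbb P_{2b-a}$ as in Section 2, with $\varepsilon=b-a$, and take $\gamma$ from Lemma 7. Set
$$j:=\lceil(4d^2+3d+3)/\gamma\rceil,\qquad k:=j+3,\qquad J:=dk,\qquad N:=r^{k-1}.$$
Suppose that $\mathbb P_b[\mathsf B_r\nleftrightarrow\partial\mathsf B_{r^k}]<r^{-dk}$ for arbitrarily large $r$. We show that $X(\omega')$ is strongly supercritical, which contradicts $2b-a<\overline s_c$. Below, "with high probability" refers to the limit along these values of $r$.

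Write $Y:=X^r(\omega)$ and $Y':=X^r(\omega')$, so that $Y\le Y'$. With high probability, these fields agree with $X(\omega)$ and $X(\omega')$ on $\mathsf B_{10N}$.

**Step 1: two properties of $\omega$.** Since $r^k=rN$, a union bound shows that with high probability:

> (P1) For every $z\in\mathsf B_{4N}$, the box $\mathsf B_r^z$ is connected to $\partial\mathsf B_{10N}$ in $Y$.

For $x,y\in\mathsf B_{2r}^w$, let $A_w(x,y)$ be the event that $x\leftrightarrow y$ in $X^r\cap\mathsf B_{4r}^w$. It depends on the columns in $\mathsf B^w_{5r}$. By Lemma 9, its probability under $\mathbb P_b$ is at least $r^{-4d^2-1}$ for large $r$. Call $w$ *good* if
$$\mathbb P[\omega'\in A_w(x,y)\mid\omega]\ge r^{-j}\qquad\text{for all }x,y\in\mathsf B_{2r}^w.$$

By Lemma 7 with $u=r^{-3d-2}$, a site fails to be good with probability at most $Cr^{-d-2}$. For $1\le i\le J$, the sphere $\partial\mathsf B^z_{11ir}$ therefore contains a site that is not good with probability at most $1/r$. For fixed $z$, these $J$ events are independent. Since $|\mathsf B_{4N}|r^{-J}\to0$, with high probability:

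> (P2) For every $z\in\mathsf B_{4N}$, one of the spheres $\partial\mathsf B_{11ir}^z$, $1\le i\le J$, consists of good sites.

**Step 2: merging the crossing clusters.** Condition on an $\omega$ satisfying (P1) and (P2). Let $\mathcal C$ be the set of clusters of $Y\cap\mathsf B_{4N}$ that meet $\partial\mathsf B_{4N}$. We use the following observation.

> $(\star)$ Split $\mathcal C$ into two families. If a sphere contained in $\mathsf B_{4N-r}$ meets both families, then it contains a site $w$ such that $\mathsf B^w_{r+1}$ meets both.

Indeed, by (P1), every site of the sphere is within distance $r$ of one of the families, and the sphere is connected because $d\ge2$.

Put $h:=\lceil\log_2|\mathsf B_{4N}|\rceil$ and $N_i:=3N-i\lfloor N/h\rfloor$ for $0\le i\le h$. Let $\sim_i$ be the equivalence relation on $\mathcal C$ generated by the pairs of clusters joined by a $Y'$-open path in $\mathsf B_{4N}\setminus\mathsf B_{N_i+r}$. It depends only on the columns of $\omega'$ outside $\mathsf B_{N_i}$, and it becomes coarser as $i$ grows. Let $u_i$ be the number of its classes that meet $\mathsf B_{N_i}$. We show that with high probability,
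$$u_{i+1}\le\max(1,u_i/2)\qquad\text{for all }i<h.\tag{9}$$

Condition further on the columns of $\omega'$ outside $\mathsf B_{N_i}$. We may assume that at least two $\sim_i$-classes meet $\mathsf B_{N_{i+1}}$. Let $\mathcal A$ be one of them.

For $N_{i+1}<\ell<N_i$, the sphere $\partial\mathsf B_\ell$ meets both $\mathcal A$ and $\mathcal C\setminus\mathcal A$. By $(\star)$, it contains a site $z$ such that $\mathsf B^z_{r+1}$ meets both. The clusters involved reach $\partial\mathsf B_{4N}$, so they cross the sphere of good sites around $z$ given by (P2). Applying $(\star)$ to that sphere gives a good site $w$ and sites $x,y\in\mathsf B_{2r}^w$, with $x$ in a cluster of $\mathcal A$ and $y$ in a cluster outside $\mathcal A$. The event $\{\omega'\in A_w(x,y)\}$ depends only on the columns in $\mathsf B^z_{16Jr}$.

Choose at least $N/(50Jrh)$ radii $\ell$ that are at least $40Jr$ apart and at least $20Jr$ from $N_i$ and $N_{i+1}$. The corresponding events are conditionally independent, and each has probability at least $r^{-j}$. If one occurs, then $\mathcal A$ is merged under $\sim_{i+1}$ with another $\sim_i$-class meeting $\mathsf B_{N_i}$. Since $N=r^{j+2}$, they all fail with probability at most $\exp(-r/(50Jh))$.

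As $h=O(\log r)$, we may take a union bound over $i$ and over the at most $|\mathsf B_{4N}|$ classes $\mathcal A$. This gives (9). Since $u_0\le2^h$ and $N_h\ge2N$, with high probability all clusters of $\mathcal C$ that meet $\mathsf B_{2N}$ are connected in $Y'\cap\mathsf B_{4N}$.

**Step 3: coarse-graining.** Let $\mathcal G_z$ be the event that:

- $\mathsf B_N^z\leftrightarrow\partial\mathsf B_{10N}^z$ in $X(\omega)$;
- any two $X(\omega)$-open paths in $\mathsf B^z_{4N}$ from $\mathsf B^z_{2N}$ to $\partial\mathsf B_{4N}^z$ are connected in $X(\omega')\cap\mathsf B^z_{4N}$.

We have shown that $\mathcal G_0$ holds with high probability. Identify $\mathbb Z^2$ with $\mathbb Z^2\times\{0\}^{d-2}$, and let $V$ be the set of $v\in\mathbb Z^2$ for which $\mathcal G_{Nv}$ fails.

For $L\ge20$, replacing $X$ by $X^{LN-1}$ makes the events considered in Lemma 10 independent. Their covariance is thus at most $C(LN)^d\,\mathsf e(LN-1)$. For a suitable large $r$, Lemma 10 therefore applies to $*$-paths in $V$, with $L_0=20$.

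A $*$-circuit surrounding $[-n+1,n-1]^2$ passes through some site $(i,0)$ with $i\ge n$, and reaches distance $i$ from it. Such a circuit lies in $V$ with negligible probability. By planar duality, outside an event of negligible probability, an infinite nearest-neighbour path avoiding $V$ starts in $[-n,n]^2$.

Let $v,v'$ be neighbours on this path. The first item in $\mathcal G_{Nv}$ provides an open path that starts in $\mathsf B_{2N}^{Nv'}$ and leaves $\mathsf B_{4N}^{Nv'}$. By the second item in $\mathcal G_{Nv'}$, it is connected in $X(\omega')$ to the corresponding path for $v'$. Hence $X(\omega')$ contains an infinite open path in $\mathbb Z^2\times[-10N,10N]^{d-2}$ starting in $\mathsf B_{(n+1)N}$. So $X(\omega')$ is strongly supercritical, which is the desired contradiction. ∎

### 5.3 Proof of Theorem 3

**The upper invariant measure as a monotone factor.** Let $\mathbb X^+$ and $\mathbb X^-$ be two copies of $(-\infty,0]\times[0,\max(\|c_+\|_\infty,\|c_-\|_\infty)]$, with Lebesgue measure. A point $(\tau,v)\in\omega_x\cap\mathbb X^+$ sets the spin at $x$ to $1$ at time $\tau$ if $v\le c_+(\chi_{x+\cdot})$. A point in $\mathbb X^-$ sets it to $0$ if $v\le c_-(\chi_{x+\cdot})$. Under $\mathbb P_s$, this constructs the spin system with $\lambda=e^{2s}$, up to a change of the unit of time. The updates preserve the order, and the outcome is increasing in $\omega$.

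Let $X^t_x$ be the spin at $x$ at time $0$, when the process starts from all ones at time $-\sqrt t$ and the spins outside $\mathsf B_t^x$ are frozen to $1$. Then $X^t$ is a monotone factor of range $t$, and it decreases to a monotone factor $X$ as $t\to\infty$.

Freezing can affect the spin at $x$ only through a chronological chain of at least $ct$ points, each within bounded distance of the previous one, in a time interval of length $\sqrt t$. The expected number of such chains of length $i=\lfloor ct\rfloor$ is at most $(C\sqrt t)^i/i!\le Ce^{-t}$. Hence $X$ has law $\nu_\lambda$ and is symmetric. Moreover, the assumption of the theorem implies that, for all $s$ outside a countable set $\mathcal N$, there is $n\in\mathbb N$ with
$$\mathbb P_s[X^t_0=1]-\mathbb P_s[X_0^{t'}=1]\le ne^{-\sqrt t/n}\qquad\text{for all }t\le t'.\tag{10}$$

For fixed $n$, the set of $s$ satisfying (10) is closed. By Baire's theorem, every open interval contains a subinterval on which (10) holds with a single $n$. On this subinterval $X$ is localisable. Theorem 2 now gives $\widetilde s_c=s_c=\overline s_c$.

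The same argument applies to $1-X$, which is a monotone factor once we exchange $\mathbb X^+$ with $\mathbb X^-$ and $s$ with $-s$. This proves both assertions of strong supercriticality.

**The subcritical estimates.** Consider either $X$ or $1-X$ at a parameter below its threshold. By monotonicity we may assume that (10) holds at this parameter, and we may assume that the density of open sites is positive. Each annulus is then crossed with positive probability, by FKG. Since we are below $\widetilde s_c$,
$$\liminf_{r\to\infty}\mathbb P_s[\mathsf B_r\leftrightarrow\partial\mathsf B_{2r}]=0.$$
Lemma 10 applies with $\epsilon(L)=CL^d\mathsf e(L)$ and shows that the one-arm probability is negligible. This settles the case of the closed sites.

For the open sites we also use that $X\le X^r$. Call $z\in\mathbb Z^d$ *marked* if $\mathsf B_r^{rz}\leftrightarrow\partial\mathsf B_{2r}^{rz}$ in $X^r$. The marks form a $6$-dependent field. Their density is at most $\mathbb P_s[\mathsf B_r\leftrightarrow\partial\mathsf B_{2r}\text{ in }X]+|\mathsf B_{2r}|\,\mathsf e(r)$, which is as small as we wish for a suitable $r$.

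Suppose that the cluster of $0$ in $X$ has at least $n>|\mathsf B_{2r}|$ sites. The set of $z$ for which $\mathsf B_r^{rz}$ meets this cluster is connected, contains $0$, has at least $n/|\mathsf B_r|$ elements, and consists of marked sites. There are at most $C^i$ connected sets of size $i$ containing $0$, and each contains at least $13^{-d}i$ sites with independent marks. A union bound gives a probability at most $e^{-cn}$. Decreasing $c$ covers the small values of $n$. This proves Theorem 3, and with it Theorem 1. ∎
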